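# Soliton Resolution in the Energy Space for the Gross–Pitaevskii Equation by a $\bar\partial$ Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the large-time behavior of every finite-energy solution of the one-dimensional Gross–Pitaevskii equation. The solution splits into dark solitons, possibly infinitely many, and radiation of explicit amplitude and frequency. The error tends to zero in the energy norm on the whole line. No weight, smallness or genericity is assumed. The proof uses, in one lemma, an angular cutoff as in the $\bar\partial$ steepest descent method of Dieng, McLaughlin and Miller, and applies to scattering data that have no smoothness at all.

## 1. Introduction

The Cauchy problem for the Gross–Pitaevskii equation
$$
iq_t+q_{xx}-2(|q|^2-1)q=0,\qquad q(x,0)=q_0(x),\quad x\in\mathbb R, \tag{1.1}
$$
is globally well posed [Zh, Ge] in the energy space $\mathcal E=\{q\in H^1_{\rm loc}(\mathbb R):E(q)<\infty\}$. Here and below
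$$
\eta:=|q|^2-1,\qquad p:=\operatorname{Im}(\bar qq_x),\qquad \mathcal H:=|q_x|^2+\eta^2,\qquad E(q):=\int_{\mathbb R}\mathcal H\,dx .
$$
For $-1<\lambda<1$ the equation has the dark soliton $Q_\lambda(x+2\lambda t)$, where
$$
Q_\lambda(x):=\mu\tanh(\mu x)-i\lambda,\qquad \mu:=\sqrt{1-\lambda^2},\qquad E(Q_\lambda)=\tfrac83\mu^3 .
$$
Solitons move at speeds below $2$, and small oscillations have group speeds above $2$. The soliton resolution conjecture predicts that every finite-energy solution eventually consists of these two kinds of waves and nothing else.

Zakharov and Shabat [ZS] integrated (1.1) by means of the self-adjoint operator
$$
L:=\begin{pmatrix}i\partial_x&-iq\\ i\bar q&-i\partial_x\end{pmatrix}.
$$
Vartanian [Va] obtained asymptotics for Schwartz-class perturbations of the background. Cuccagna and Jenkins [CJ] used $\bar\partial$ methods to prove resolution into solitons in the region $|x|<2t$, for data approaching $\tanh x$ in a weighted Sobolev space. Wang and Fan [WF] treated the regions $|x|>2t$ and $|x|\approx 2t$, also under weighted hypotheses. In the energy space itself, the asymptotic results known to us are perturbative and local in space. The basic ones are those of Béthuel, Gravejat and Smets [BGS, GS], who proved that a solution starting near one soliton converges weakly to a soliton in a moving frame.

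The obstacle for general $q_0\in\mathcal E$ lies in the scattering data. The $\bar\partial$ method of Dieng, McLaughlin and Miller [DMM] needs one derivative of the reflection coefficient $r$. Finite energy gives only weighted integrability of $\log(1-|r|^2)$. Moreover, $L$ may have infinitely many eigenvalues, and singular spectrum is not excluded.

To state the result, let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $L$ in $(-1,1)$ at $t=0$, and let $\mu_j:=(1-\lambda_j^2)^{1/2}$. Parametrize the rest of the spectrum by $k\in\mathbb R\setminus\{0\}$ and set
$$
\lambda:=\operatorname{sgn}(k)\sqrt{1+k^2},\qquad v(k):=-\frac{2(2k^2+1)}{\lambda},\qquad h(k):=-\tfrac12v'(k)=\frac{k(2k^2+3)}{\lambda^3}>0. \tag{1.2}
$$
Then $k\mapsto v(k)$ is a bijection onto $\{|v|>2\}$. Let $\ell(k):=\log|a(k)|\ge0$, where $1/a$ is the renormalized transmission coefficient of $q_0$ constructed in Section 3.1. For rapidly decaying perturbations, $\ell=-\frac12\log(1-|r|^2)$. Define $\alpha(k)\ge0$ by
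$$
\alpha(k)^2:=\frac{4k^2\ell(k)}{\pi\lambda^2h(k)} .
$$
Given a real function $\Phi(x,t)$, put, for $|x|>2t$ and with $k$ determined by $v(k)=x/t$,
$$
\eta_{\rm rad}:=\frac{\alpha}{\sqrt t}\cos\vartheta,\qquad w_{\rm rad}:=-\frac{\alpha}{\sqrt t}\,(k\sin\vartheta+i\lambda\cos\vartheta),\qquad \vartheta:=-\frac{4k^3}{\lambda}\,t+\Phi(x,t). \tag{1.3}
$$
For $|x|\le 2t$ put $\eta_{\rm rad}=w_{\rm rad}=0$.

**Theorem 1.1.** *Let $q$ solve (1.1) with $q_0\in\mathcal E$. Then*
$$
E(q_0)=\frac83\sum_j\mu_j^3+\frac8\pi\int_{\mathbb R}k^2\ell(k)\,dk. \tag{1.4}
$$
*There are positions $x_j(t)=-2\lambda_jt+o(\sqrt t)$, real phases $\gamma_j(t)$, and a real function $\Phi(x,t)$, constant in $x$ on each cell of a partition of $\mathbb R$ into intervals of length $2\sqrt t$, with the following property. Let $q_j:=e^{i\gamma_j(t)}Q_{\lambda_j}(x-x_j(t))$ and $\eta_j:=|q_j|^2-1$. Then for every finite $N\ge 0$,*
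$$
\lim_{t\to+\infty}\Big(\Big\|\eta-\sum_{j\le N}\eta_j-\eta_{\rm rad}\Big\|_{L^2(\mathbb R)}^2+\Big\|q_x-\sum_{j\le N}\partial_xq_j-q\,w_{\rm rad}\Big\|_{L^2(\mathbb R)}^2\Big)=\frac83\sum_{j>N}\mu_j^3. \tag{1.5}
$$

Several points deserve comment.

- The right side of (1.5) tends to zero as $N\to\infty$. If there are exactly $N$ eigenvalues, it vanishes, and then also $\|\eta-\sum_j\eta_j\|_{L^\infty}\to0$.
- The estimate covers the whole line, including the sonic regions $|x|\approx2t$. Black solitons and zeros of $q$ are allowed.
- The statement uses $\eta$ and $q_x$ because $q$ need not have limits as $x\to\pm\infty$. The factor $q$ in front of $w_{\rm rad}$ carries the local phase of the background.
- We obtain no rate and no formula for $\Phi$. See the remark at the end.

The main idea of [DMM] is to interpolate in the angular variable between the true scattering data and their value at the stationary point. Stokes' theorem then replaces a problem on the real axis by area integrals over sectors. Our compactness argument also freezes the data, and uses sectors and area integrals in Lemma 2.1. There we apply the non-analytic extension to a localizing factor. The scattering data are then sampled only off the axis, where almost everywhere nontangential convergence is enough.

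The other ingredients have the following origins. The gauge and the renormalization in Section 3.1 are those of Koch and Liao [KL], who also represented the energy by a positive measure. Our proof that this measure has no singular part follows the step-by-step method of Killip and Simon [KS]. The entire transfer matrix is used in the spirit of [BM] and [ELS], and the local model is that of Its [It]. Upgrading a local model to strong convergence by a conservation law is a strategy used by Chen [Ch] for $L^2$ solutions on zero background, where there are no solitons.

## 2. The linear problem as a guide

The following lemma contains the non-analytic extension. Inequalities of this type go back to Carleman and Levinson; see [Dy] for their relation to $\bar\partial$.

**Lemma 2.1.** *Let $\Diamond:=\{|\operatorname{Re}\xi|+|\operatorname{Im}\xi|\le1\}$ and $N\ge1$. Every $f$ analytic near $\Diamond$ satisfies*
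$$
\sup_{|\xi|\le1/4}|f(\xi)|\le C_N\iint_\Diamond e^{-N/|\operatorname{Im}\xi|}\,|f(\xi)|\,dA .
$$

*Proof.* Let $\kappa$ be smooth, equal to $1$ on $[-\pi/8,\pi/8]$ and to $0$ outside $(-\pi/4,\pi/4)$. Put
$$
\chi(\xi):=\kappa(\arg(1-\xi))\,\kappa(\arg(1+\xi))\exp\Big(-\frac{8N}{1-\xi}-\frac{8N}{1+\xi}\Big).
$$
This function is smooth and supported in $\Diamond$, where $\operatorname{Re}(1\mp\xi)^{-1}\ge(\sqrt2\,|1\mp\xi|)^{-1}$. Only the angular factors contribute to $\bar\partial\chi$. Their derivatives are $O(|1\mp\xi|^{-1})$ and are supported in sectors where $|\operatorname{Im}\xi|\ge\sin(\pi/8)|1\mp\xi|$. Hence $|\bar\partial\chi|\le Ce^{-N/|\operatorname{Im}\xi|}$. Stokes' theorem gives
$$
\chi(\xi_0)f(\xi_0)=-\frac1\pi\iint\frac{\bar\partial\chi(\xi)\,f(\xi)}{\xi-\xi_0}\,dA .
$$
The disc $|\xi_0|\le1/4$ lies at positive distance from the sectors, and $|\chi|$ is bounded below on it. ∎

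Dilation and translation give two consequences.

**(A)** Let $f_n$ be analytic on discs exhausting $\mathbb C$. Suppose that on each bounded set $|f_n|\le e^{N/|\operatorname{Im}\xi|}$ for some $N$ and all large $n$. Then a subsequence converges locally uniformly to an entire function.

**(B)** An entire function bounded by $C(1+|\xi|)(1+|\operatorname{Im}\xi|^{-3})$ is a polynomial of degree at most one.

As motivation only, we sketch how these facts produce the stationary phase amplitude for $iq_t+q_{xx}=0$ with $q_0\in L^2$. For $\pm\operatorname{Im}k>0$ let $f(x,t,k):=\int_x^{\pm\infty}q(x',t)e^{2ik(x'-x)}dx'$. The function
$$
F(k):=e^{2i(kx+2k^2t)}f(x,t,k)-f(0,0,k)
$$
has no jump on $\mathbb R$ and is entire. Put $x=-4k_0t$ and $k=k_0+\xi/\sqrt t$. For most $k_0$, the maximal inequality gives $|f(x,t,k)|\le C/|\operatorname{Im}\xi|$. Also $f(0,0,k)$ tends to constants $c_\pm$, with $c_+-c_-=\hat q_0(k_0):=\int q_0e^{2ik_0x}dx$.

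By (A), $F$ has an entire limit $e^{4i\xi^2}\beta(\xi)-c_\pm$ with $|\beta|\le C/|\operatorname{Im}\xi|$. By (B), $e^{-4i\xi^2}F'=\beta'+8i\xi\beta$ is a polynomial. It is bounded on the imaginary axis, so it is a constant $d$. Integrating $F'$ along the diagonal gives $|d|/4=|\hat q_0(k_0)|/(2\sqrt\pi)$, which is the classical amplitude. No derivative of $\hat q_0$ was used.

## 3. Proof of Theorem 1.1

Sections 3.1–3.3 construct the scattering data, prove (1.4) and find the time dependence. Section 3.4 is the nonlinear version of Section 2, and bounds the energy of the radiation from below. Section 3.5 does the same for the solitons. In Section 3.6 we observe that these lower bounds add up to the total energy, which forces (1.5).

Constants may depend on an upper bound for $E$. We use freely that $\|q\|_\infty\le C$ and
$$
\eta(x)^2\le C\int_{x-1}^{x+1}\mathcal H\,dx' . \tag{3.1}
$$
We say that $q_n\to q$ in $\mathcal E$ if $q_n\to q$ locally uniformly and $(q_n',\eta_n)\to(q',\eta)$ in $L^2$. The Pauli matrices are denoted by $\sigma_1$ and $\sigma_3$.

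### 3.1. Jost solutions without decay

The equation $L\psi=\lambda\psi$ reads
$$
\psi_x=\mathbf A\psi,\qquad \mathbf A:=\begin{pmatrix}-i\lambda&q\\ \bar q&i\lambda\end{pmatrix}. \tag{3.2}
$$
The flux $J(\psi):=|\psi_2|^2-|\psi_1|^2$ satisfies $J_x=-2\operatorname{Im}\lambda\,|\psi|^2$.

Write $\lambda=\frac12(\zeta+\zeta^{-1})$ and $k=\frac12(\zeta-\zeta^{-1})$ with $\zeta\in\mathbb C_+$, so that $\operatorname{Im}k>0$. The domain $\Omega:=\{\zeta\in\mathbb C_+:|\zeta|>1\}$ corresponds to $\operatorname{Im}\lambda>0$, and real $\zeta$ with $|\zeta|>1$ correspond to (1.2). Put
$$
\Delta:=\zeta^2-|q|^2,\qquad \mathbf G:=\Delta^{-1/2}\begin{pmatrix}\zeta&iq\\-i\bar q&\zeta\end{pmatrix},
$$
with $\Delta^{1/2}\sim\zeta$ at infinity. Then $\det\mathbf G=1$, and $\mathbf G\in SU(1,1)$ for real $\zeta$ with $|\zeta|>|q|$. A direct computation turns (3.2) into
$$
(\mathbf G\psi)_x=\begin{pmatrix}-i(k+g_0+g_1)&b_1\\ b_2&i(k+g_0+g_1)\end{pmatrix}\mathbf G\psi, \tag{3.3}
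$$
where
$$
g_0:=\frac{p-\zeta\eta}{\zeta^2-1},\qquad g_1:=\frac{\eta g_0}{\Delta},\qquad b_1:=\frac{i\zeta q_x+\eta q}{\Delta},\qquad b_2:=\frac{-i\zeta\bar q_x+\eta\bar q}{\Delta}.
$$
Thus $g_0,b_1,b_2\in L^2$ and $g_1\in L^1$. Let $\Theta$ be a primitive of $k+g_0$ in $x$. Until Section 3.3 we take $\Theta(0)=0$.

**Lemma 3.1.** *For $\zeta\in\mathbb C_+$, (3.2) has unique solutions $\psi_\pm=e^{\pm i\Theta}\mathbf G^{-1}\mathbf m_\pm$ with $\mathbf m_+\to(0,1)^T$ as $x\to+\infty$ and $\mathbf m_-\to(1,0)^T$ as $x\to-\infty$. They have these properties.*

- *The vectors $\mathbf m_\pm$ are analytic in $\zeta$, continuous in $q\in\mathcal E$, and bounded uniformly in $x$, locally uniformly in $\zeta$. The value $\mathbf m_\pm(x)$ depends only on $q$ between $x$ and $\pm\infty$.*
- *The function $a(\zeta):=\det(\psi_-,\psi_+)$ vanishes exactly at the points $\zeta_j=\lambda_j+i\mu_j$. There $\psi_-=c_j\psi_+$ and*
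$$
|\partial_\lambda a|=|c_j|\,\|\psi_+\|_{L^2}^2\neq0. \tag{3.4}
$$
- *As $\zeta\to i\infty$, $a(\zeta)=1+iE\zeta^{-3}+o(|\zeta|^{-3})$.*

*Proof.* For $\mathbf m_+=(m_1,m_2)^T$ we solve
$$
m_1(x)=-\int_x^\infty e^{i\int_x^y(2k+2g_0+g_1)}b_1m_2\,dy,\qquad m_2(x)=1-\int_x^\infty(ig_1m_2+b_2m_1)\,dy .
$$
Since $|\int_x^yg_0|\le C\sqrt{y-x}$, the exponential is bounded by $Ce^{-(y-x)\operatorname{Im}k}$. Eliminating $m_1$ gives a Volterra equation for $m_2$, with kernel dominated by
$$
|g_1(y)|+C|b_1(y)|\int_{-\infty}^ye^{-(y-x')\operatorname{Im}k}|b_2(x')|\,dx' .
$$
This is integrable in $y$ by Young's inequality. The Volterra series gives the first item, and $\mathbf m_-$ is treated in the same way. The determinant of two solutions is constant, so every solution decaying at $\pm\infty$ is a multiple of $\psi_\pm$. This gives uniqueness and locates the zeros of $a$.

At a zero, differentiating (3.2) in $\lambda$ gives $\partial_\lambda a=-2ic_j\int\psi_{+,1}\psi_{+,2}\,dx$. Since $\sigma_1\bar\psi_+$ is also an eigenfunction, $\psi_{+,1}$ is a constant unimodular multiple of $\bar\psi_{+,2}$. This proves (3.4).

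As $\zeta\to i\infty$, we have $g_0\to0$, $\zeta b_1\to iq_x$ and $\zeta b_2\to-i\bar q_x$ in $L^2$, and $\zeta^3g_1\to-\eta^2$ in $L^1$. Hence $m_2=1+O(|\zeta|^{-3})$. The kernel in the equation for $m_1$ is a multiple of an approximate identity, so $\zeta^2m_1\to q_x$ in $L^2$. Substituting in $a=m_2(-\infty)$ proves the last item. ∎

For $\zeta\in\Omega$, the flux identity shows that $\psi_+$ is proportional to $(s_+,1)^T$ and $\psi_-$ to $(1,s_-)^T$, with $|s_\pm|<1$.

### 3.2. The trace formula

Near a real point $k_*\ne0$ we use $k$ as the coordinate. Let $\mathcal U=\{|k-k_*|<\delta,\ \operatorname{Im}k>0\}$, with $\delta$ so small that $|\zeta|>1$ on the closure.

We need a cutting operation. If $|\eta(X)|\le\frac12$, let
$$
\tilde q(x):=q(X)\big[1+\min(1,|x-X|)\,(|q(X)|^{-1}-1)\big],
$$
which has energy $O(\eta(X)^2)$. Let $q^{X,\pm}$ equal $q$ for $\pm(x-X)\ge0$ and $\tilde q$ elsewhere.

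**Lemma 3.2.** *For $q\in\mathcal E$, the function $a$ has nontangential limits at almost every real $k$. The function $\ell=\log|a|$ is nonnegative there and satisfies (1.4). Moreover, $\log|a|\ge-C$ on $\mathcal U$.*

*Proof.* *Step 1: a kernel.* For $\zeta\in\Omega$ define
$$
K(\lambda',\zeta):=\frac{i\,(\zeta-1/(2\lambda'))}{(\zeta^2-1)(\zeta^2-2\lambda'\zeta+1)}\quad(|\lambda'|\ge1),\qquad K(\cos\phi,\zeta):=\frac{3B(\phi,\zeta)}{8\sin^3\phi}\quad(0<\phi<\pi),
$$
where
$$
B:=\log\frac{\zeta-e^{i\phi}}{\zeta-e^{-i\phi}}+\frac{2i\sin\phi\,(\zeta+\cos\phi)}{\zeta^2-1}.
$$
The function $B$ vanishes at $\phi=0$ and $\phi=\pi$, and
$$
\partial_\phi B=\frac{4i\sin^2\phi\,(2\zeta\cos\phi-1)}{(\zeta^2-1)(\zeta^2-2\zeta\cos\phi+1)}.
$$
These formulas, with $\zeta^2-2\lambda'\zeta+1=2\zeta(\lambda-\lambda')$, give the following.

(a) $K$ is continuous in $\lambda'\in\mathbb R$ and vanishes at $\pm\infty$.

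(b) $\zeta^3K\to i$ as $\zeta\to i\infty$, boundedly in $\lambda'$.

(c) Let $\zeta\to\pm1$ along the ray in $\Omega$ that makes the angle $\pi/4$ with $\mathbb R$. Then $(\zeta\mp1)^3K$ converges boundedly, and the limit is nonzero exactly at $\lambda'=\pm1$.

(d) Let $k'$ correspond to $\lambda'$ by (1.2), and let $I$ be an interval slightly larger than the diameter of $\mathcal U$. Then $K-\mathbf 1_I(k')/(8ik'^2(k'-k))$ is analytic and uniformly bounded on $|k-k_*|<\delta$, and is imaginary for real $k$.

*Step 2: a representation.* Call $q$ *flat* if it is constant near $+\infty$ and near $-\infty$. For flat $q$, the function $a^{\rm cl}:=a\exp(-i\int g_0\,dx)$ is the classical reciprocal transmission coefficient, and $(1-\zeta^{-2})a^{\rm cl}$ is analytic on $\mathbb C\setminus\{0\}$. If $q$ is also smooth, the classical theory [FT, Part I, Chapter I] gives
$$
a^{\rm cl}(\zeta)=\prod_j\frac{\zeta-\zeta_j}{\zeta-\bar\zeta_j}\exp\Big(\frac1{\pi i}\int_{\mathbb R}\frac{\log|a(s)|}{s-\zeta}\,ds\Big).
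$$
Here the product is finite, and $\log|a(s)|=\log|a(1/s)|\ge0$ decays rapidly at infinity.

The difference $\log a-\log a^{\rm cl}$ is a linear polynomial divided by $\zeta^2-1$, and it is determined by the condition $\log a=O(\zeta^{-3})$. Therefore
$$
\log a=\sum_jB(\arg\zeta_j,\zeta)+\frac1{\pi i}\int_{\mathbb R}\frac{(s^2-1)\log|a(s)|}{(\zeta^2-1)(s-\zeta)}\,ds.
$$
Folding the integral by $s\mapsto1/s$ gives
$$
\log a(\zeta)=\int_{\mathbb R}K(\lambda',\zeta)\,d\rho(\lambda'),\qquad \zeta\in\Omega. \tag{3.5}
$$
The positive measure $\rho$ equals $\frac83\sum\mu_j^3\delta_{\lambda_j}$ on $(-1,1)$ and $\frac8\pi k^2\ell\,dk$ elsewhere. By (b) and Lemma 3.1, its mass is $E$.

Smooth flat functions are dense in $\mathcal E$, by cutting and mollifying. By (a) and vague compactness, (3.5) therefore holds for every $q\in\mathcal E$ with some finite positive $\rho$. Its mass is again $E$, by (b) and Lemma 3.1. By Hurwitz's theorem it has the same form on $(-1,1)$.

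By (d), on $\mathcal U$ the function $\log|a|$ is the Poisson integral of $\pi\mathbf 1_I\rho/(8k'^2)$ plus $O(E\operatorname{Im}k)$. This proves the lower bound. Fatou's theorem gives the nontangential limits, and shows that the absolutely continuous part of $\rho$ is $\frac8\pi k^2\ell\,dk$.

*Step 3: there is no singular part.* Let $\rho_s[q]$ be the singular part of $\rho$ on $\{|\lambda'|\ge1\}$. On $|\lambda'|>1$ it is determined by the singular part of the weak limit of $\log|a(k+i\epsilon)|\,dk$ as $\epsilon\downarrow0$. By (c), its atoms at $\pm1$ are determined by $\lim(\zeta\mp1)^3\log a$. In particular $\rho_s[q]=0$ for flat $q$.

Evaluating the four determinants at $X$ gives
$$
\frac{a[q]\,a[\tilde q]}{a[q^{X,+}]\,a[q^{X,-}]}=\frac{(1-s_-s_+)(1-\tilde s_-\tilde s_+)}{(1-\tilde s_-s_+)(1-s_-\tilde s_+)}.
$$
Each factor on the right has positive real part for $\operatorname{Im}\lambda>0$. Its logarithm is therefore locally bounded in $L^2$ on horizontal lines, and is $O(|\log|\zeta\mp1||)$ on the rays in (c). It contributes no singular part and no atom. Hence
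$$
\rho_s[q]=\rho_s[q^{X,+}]+\rho_s[q^{X,-}].
$$
Cut at $X$ and then at $-X$. The middle piece is flat, so the mass of $\rho_s[q]$ is at most the total energy of the two outer pieces. This tends to zero as $X\to\infty$. ∎

**Lemma 3.3.** *There are $\epsilon_0,c,C>0$, depending on $\mathcal U$ and $E$, such that whenever $|\eta(x)|\le\epsilon_0$,*
$$
\mathbf M:=(\mathbf m_-,\mathbf m_+)=\begin{pmatrix}1&\beta_+\\ \beta_-&1\end{pmatrix}\begin{pmatrix}A_-&0\\0&A_+\end{pmatrix},\qquad |\beta_\pm|\le C,\quad |A_\pm|\ge c\quad\text{on }\mathcal U. \tag{3.6}
$$
*Let $\Psi_0(k):=(\psi_-,\psi_+)|_{x=0}$. For almost every real $k_0$:*

- *$\Psi_0$ has an invertible nontangential limit $\Psi_0(k_0)$, whose columns satisfy $|J|\le1$;*
- *for each $R$ there is $N$ with $|\Psi_0(k_0+\epsilon\xi)^{-1}|\le e^{N/\operatorname{Im}\xi}$ for $|\xi|\le R$, $\operatorname{Im}\xi>0$ and small $\epsilon>0$.*

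*Proof.* We have
$$
\beta_+=\frac{\zeta s_++iq}{\zeta-i\bar qs_+},\qquad \beta_-=\frac{\zeta s_--i\bar q}{\zeta+iqs_-}. \tag{3.7}
$$
These are bounded if $\epsilon_0$ is small. Cut at $X=x$. Integrating (3.3) for $\tilde q$ over $[X-1,X]$ gives $\mathbf m_-[\tilde q](X)=(1,0)^T+O(|\eta(X)|)$, uniformly on $\mathcal U$. The right side is symmetric. Hence
$$
a[q^{X,\pm}]=A_\pm(X)\,\big(1+O(|\eta(X)|)\big), \tag{3.8}
$$
and Lemma 3.2 gives $|A_\pm|\ge c$.

Now fix a large $X$. The matrix $\Psi_0$ differs from $\mathbf M(X)$ by left and right factors that are analytic and invertible across the diameter of $\mathcal U$. The functions $\beta_\pm(X)$ and $1/A_\pm(X)$ are bounded. So $\Psi_0$ has nontangential limits almost everywhere, and they are invertible because $|a|\ge c$.

Harnack's inequality, applied to the positive harmonic functions $\log(|A_\pm|/c)$, gives
$$
\log\frac{|A_\pm(k_0+\epsilon\xi)|}{c}\le \frac{C_R}{\operatorname{Im}\xi}\log\frac{|A_\pm(k_0+i\epsilon)|}{c}\qquad(|\xi|\le R).
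$$
This proves the second item.

Finally, for real $k$ the flux is independent of $x$ and $\Theta$ is real. Thus $0\le J(\psi_+)\le|A_+(X)|^2$ for every large $X$. By (1.4) for $q^{X,+}$, we have $\log|a[q^{X,+}]|\to0$ in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$ as $X\to\infty$. So (3.8) gives $J(\psi_+)\le1$ almost everywhere. Likewise $0\le-J(\psi_-)\le1$. ∎

### 3.3. Time dependence

We use the following form of well-posedness [Zh, Ge]. The solution satisfies $q-q_0\in C(\mathbb R;H^1)$ and conserves $E$. If $q_0^n-q_0\to0$ in $H^1$, then $q^n-q\to0$ in $H^1$, locally uniformly in time. If $q_0'$ lies in every $H^m$, then $q-q_0$ is smooth in time with values in every $H^m$. Mollifying $q_0$ thus approximates $q$ by smooth solutions.

The local conservation laws for mass and momentum define functions $\mathsf M,\mathsf P$ that vanish at $(0,0)$ and satisfy
$$
\mathsf M_x=\eta,\qquad \mathsf M_t=-2p,\qquad \mathsf P_x=p,\qquad \mathsf P_t=\tfrac12\eta_{xx}-2|q_x|^2-2\eta-\eta^2 .
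$$
Testing against a function of $x$ shows that $\mathsf M,\mathsf P$ converge locally uniformly under the approximation. They are therefore defined and continuous for every finite-energy solution. From now on we use the primitive
$$
\Theta(x,t,\zeta):=k(x+2\lambda t)+\frac{\mathsf P-\zeta\mathsf M}{\zeta^2-1}.
$$

**Lemma 3.4.** *As $t\to+\infty$, $|\mathsf M|+|\mathsf P|=o(\sqrt{|x|+t})$ uniformly in $x$. Moreover, there is a matrix $\mathbf T(x,t,\lambda)$, entire in $\lambda$ and belonging to $SU(1,1)$ for real $\lambda$, such that*
$$
(\psi_-,\psi_+)(x,t,\zeta)=\mathbf G^{-1}\mathbf Me^{-i\Theta\sigma_3}=\mathbf T(x,t,\lambda)\,\Psi_0(\zeta). \tag{3.9}
$$
*Here $\Psi_0$ belongs to $q_0$. In particular $a$ and the constants $c_j$ do not depend on $t$.*

*Proof.* We have
$$
(\partial_t\pm2\partial_x)(\mathsf M\pm\mathsf P)=\pm\big(\tfrac12\eta_{xx}-2|q_x|^2-\eta^2\big).
$$
Convolve in $x$ with a bump function of fixed width $R\ge1$. The right side becomes $O(1/R)$, while $\mathsf M$ and $\mathsf P$ change by $O(\sqrt R)$. At time zero they are $o(\sqrt{|x|})$, since $\eta,p\in L^2$. Integrating along characteristics up to time $t$, with $R=t^{2/3}$, proves the first claim.

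For a smooth solution, (3.2) is compatible with
$$
\psi_t=\Big[2\lambda\mathbf A+i\begin{pmatrix}-\eta&q_x\\-\bar q_x&\eta\end{pmatrix}\Big]\psi .
$$
Let $\mathbf T$ be the joint fundamental solution with $\mathbf T(0,0)=\mathbb I$. As $x\to+\infty$, the functions $q_x,q_t,\eta,\eta_{xx}$ tend to zero locally uniformly in $t$. Hence $\mathbf m:=e^{-i\Theta}\mathbf G\mathbf T\psi_+(0,0)$ satisfies
$$
\mathbf m_t=\big[-2ik\lambda(\sigma_3+\mathbb I)+o(1)\big]\mathbf m\qquad(x\to+\infty).
$$
So the limit $(0,1)^T$ persists in time, and $\mathbf m=\mathbf m_+$. The same argument applies to $\psi_-$, which proves (3.9) for smooth solutions.

For each smooth approximant choose $x'\in[0,1]$ with $\int_0^t|q_x(x',s)|^2ds\le tE$. Integrating along the path $(0,0)\to(x',0)\to(x',t)\to(x,t)$ bounds $\mathbf T$ locally in $\lambda$, uniformly over the approximants. Montel's theorem and the continuity in Lemma 3.1 give the general case. ∎

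### 3.4. The model problem at a stationary point

Set $\mathcal H_*(v(k)):=\lambda^2\alpha^2=4k^2\ell/(\pi h)$. Since $|dv|=2h\,dk$,
$$
\int_{|v|>2}\mathcal H_*\,dv=\frac8\pi\int_{\mathbb R} k^2\ell\,dk=:E_{\rm rad}.
$$
Let $\mathbf R_\gamma$ be the pair $(\eta_{\rm rad},w_{\rm rad})$ with constant phase $\Phi\equiv\gamma$, and define
$$
m_t(v):=\frac{\sqrt t}2\int_{|x-vt|\le\sqrt t}\mathcal H\,dx,\qquad D_t(v):=\min_\gamma\frac{\sqrt t}2\int_{|x-vt|\le\sqrt t}\big|(\eta,\bar qq_x)-\mathbf R_\gamma\big|^2dx .
$$
Call $v$ *$\Lambda$-good at time $t$* if
$$
\int_{|x-vt|\le R}\mathcal H\,dx\le\frac{\Lambda R}{t}\qquad\text{for all }R>0 .
$$
By the Hardy–Littlewood inequality, the velocities that are not $\Lambda$-good have measure at most $CE/\Lambda$.

**Proposition 3.5.** *For almost every $v_0$ with $|v_0|>2$ the following holds. If $t_n\to\infty$ and $v_0$ is $\Lambda$-good at every $t_n$, then*
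$$
\liminf m_{t_n}(v_0)\ge\mathcal H_*(v_0).
$$
*If in addition $m_{t_n}(v_0)\to\mathcal H_*(v_0)$, then $D_{t_n}(v_0)\to0$.*

*Proof.* Let $v_0=v(k_0)$, where $k_0$ is as in Lemma 3.3 for $q_0$, and $v_0$ is an $L^2$ Lebesgue point of $\alpha$. We may pass to subsequences freely. Write
$$
t=t_n,\quad x=v_0t+y\sqrt t,\quad k=k_0+\frac{\xi}{\sqrt t},\quad \tau=\operatorname{Im}\xi,\quad h=h(k_0),\quad \Theta_0=\Theta|_{k=k_0}\in\mathbb R .
$$
Since $v=-2\,d(k\lambda)/dk$, Lemma 3.4 gives, locally uniformly in $(y,\xi)$,
$$
\Theta-\Theta_0\to\varphi:=y\xi+h\xi^2. \tag{3.10}
$$
Goodness means that $\int_{|y|\le R}t\mathcal H\,dy\le\Lambda R$ for all $R$. By (3.1), $\eta\to0$ uniformly on $|x-v_0t|\le t^{3/4}$, so (3.6) holds there.

*Step 1: bounds off the axis.* The Riccati equation coming from (3.3), together with $|\beta_+|\le C$, gives
$$
|\partial_x\beta_++2ik\beta_+|\le C\sqrt{\mathcal H}.
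$$
Integrate leftwards from $v_0t+t^{3/4}$, and treat $\beta_-$ symmetrically. For fixed $y$ and $\xi$, Cauchy–Schwarz yields
$$
\limsup_n|\beta_\pm|\le C\limsup_n\int_{\mathbb R}e^{-2\tau|y'-y|}\sqrt{t\mathcal H}\,dy'\le C_y\tau^{-1/2}\qquad(\tau\ge1), \tag{3.11}
$$
with $C_y$ independent of $\xi$.

Now $A_+A_-(1-\beta_+\beta_-)=a(k)\to a(k_0)$ and $|A_\pm|\ge c$. So at $y=0$ the $A_\pm$ stay bounded at $\xi=iR$, for one large $R$. Harnack's inequality then gives $|A_\pm|\le e^{N/\tau}$ on each bounded set of $\xi$, for some $N$.

*Step 2: crossing the axis.* Put $\mathbf Y_n(y,\xi):=e^{i\Theta_0\sigma_3}\mathbf G\mathbf T$. This is analytic in $\xi$ on discs exhausting $\mathbb C$. It lies in $SU(1,1)$ for real $\xi$, so $\mathbf Y_n(y,\bar\xi)=\sigma_1\overline{\mathbf Y_n(y,\xi)}\sigma_1$. For $\tau>0$, (3.9) says that
$$
\mathbf Y_n=\big(e^{i\Theta_0\sigma_3}\mathbf Me^{-i\Theta_0\sigma_3}\big)\,e^{-i(\Theta-\Theta_0)\sigma_3}\,\Psi_0(k)^{-1}. \tag{3.12}
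$$
By Step 1, (3.10) and Lemma 3.3, statement (A) of Section 2 applies to $\mathbf Y_n(0,\cdot)$. It gives an entire limit.

The functions $u_n(y):=\sqrt t\,b_1|_{k=k_0}\,e^{2i\Theta_0}$ are bounded in $L^2_{\rm loc}$, so we may assume $u_n\rightharpoonup u$. By (3.3),
$$
\partial_y\mathbf Y_n=\Big[\begin{pmatrix}-i\xi&u_n\\ \bar u_n&i\xi\end{pmatrix}+o(1)\Big]\mathbf Y_n,
$$
where the error tends to zero in $L^1_{\rm loc}(dy)$, locally uniformly in $\xi$. By Gronwall's inequality and the Arzelà–Ascoli theorem, $\mathbf Y_n\to\mathbf Y$ locally uniformly in $(y,\xi)$, and
$$
\mathbf Y_y=\begin{pmatrix}-i\xi&u\\ \bar u&i\xi\end{pmatrix}\mathbf Y. \tag{3.13}
$$

In the limit of (3.12) the scattering data are frozen at $k_0$. Reusing the letters for the limits, we have for $\tau>0$
$$
\mathbf Y\Psi_0(k_0)=\mathbf B\begin{pmatrix}A_-&0\\0&A_+\end{pmatrix}e^{-i\varphi\sigma_3},\qquad \mathbf B:=\begin{pmatrix}1&\beta_+\\ \beta_-&1\end{pmatrix}. \tag{3.14}
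$$
Here $|A_\pm|\ge c$, $A_+A_-(1-\beta_+\beta_-)=a(k_0)$, and $|\beta_\pm|\le C_y\tau^{-1/2}$ for $\tau\ge1$. Also $|\beta_\pm|\le1$, because for real $\zeta$ the maps (3.7) preserve the unit disc.

*Step 3: an equation in $\xi$.* Fix $y$ and let primes denote $\partial_\xi$. The matrix $\mathcal A:=\mathbf Y'\mathbf Y^{-1}$ is entire, and for $\tau>0$
$$
\mathcal A=\mathbf B'\mathbf B^{-1}+\mathbf B\big[\operatorname{diag}(A_-'/A_-,A_+'/A_+)-i\varphi'\sigma_3\big]\mathbf B^{-1}.
$$
For $\tau\ge R=R(y)$ we have $|\beta_\pm|\le\frac12$ and $c\le|A_\pm|\le C$, and so $\beta_\pm'$ and $A_\pm'/A_\pm$ are $O(1/\tau)$. For $0<\tau\le R$, the Schwarz–Pick and Harnack inequalities along vertical lines give
$$
1-|\beta_\pm|\ge c\tau,\qquad |\beta_\pm'|\le C/\tau,\qquad |A_\pm'/A_\pm|\le C/\tau^2 .
$$
With the reflection symmetry, it follows that $|\mathcal A|\le C(1+|\xi|)(1+|\operatorname{Im}\xi|^{-3})$. By (B), $\mathcal A$ is a polynomial of degree at most one.

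As $\xi=i\tau\to i\infty$,
$$
\mathcal A=\frac{-i\varphi'}{1-\beta_+\beta_-}\begin{pmatrix}1+\beta_+\beta_-&-2\beta_+\\2\beta_-&-1-\beta_+\beta_-\end{pmatrix}+O(\tau^{-1}).
$$
The off-diagonal entries are $O(\tau^{1/2})$, so they are constant. This forces $\beta_\pm=O(1/\tau)$, which in turn determines the diagonal. Using the symmetry once more,
$$
\mathbf Y_\xi=\begin{pmatrix}-i(y+2h\xi)&d(y)\\ \overline{d(y)}&i(y+2h\xi)\end{pmatrix}\mathbf Y. \tag{3.15}
$$
The $(1,2)$ entry of the compatibility condition for (3.13) and (3.15) is
$$
d_y=-2i\xi d+2i(y+2h\xi)u.
$$
Therefore $d=2hu$ and
$$
u(y)=u_0\,e^{iy^2/(2h)}
$$
for a constant $u_0$.

*Step 4: the amplitude.* At $y=0$, (3.15) is the parabolic cylinder system of Its. Put $\nu:=|d(0)|^2/(4h)=h|u_0|^2$. By the standard expansion of Weber functions [DLMF, 12.9.1], the system has solutions with
$$
\mathbf z_+=\xi^{-i\nu}e^{ih\xi^2}\big[(0,1)^T+O(\xi^{-1})\big],\qquad -\tfrac\pi2<\arg\xi<\pi,
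$$
$$
\mathbf z_-=(-\xi)^{i\nu}e^{-ih\xi^2}\big[(1,0)^T+O(\xi^{-1})\big],\qquad 0<\arg\xi<\tfrac{3\pi}2 .
$$
Up to scalars, these are the only solutions that decay along $\arg\xi=\pi/4$ and $\arg\xi=3\pi/4$, respectively. So the columns of (3.14) are $C_-\mathbf z_-$ and $C_+\mathbf z_+$.

For real $\xi$, the matrix $\mathbf Y$ preserves $J$. Letting $\xi\to\pm\infty$ and using Lemma 3.3, we get $|C_\pm|\le1$. Letting $\xi\to i\infty$, we get $|A_\pm|\to|C_\pm|e^{\pi\nu/2}$. Thus $|a(k_0)|\le e^{\pi\nu}$, that is,
$$
|u_0|^2\ge\frac{\ell(k_0)}{\pi h}=\Big(\frac{\lambda\alpha}{2k}\Big)^2. \tag{3.16}
$$
Here and in Step 5, $k,\lambda,\zeta,\alpha$ are evaluated at $k_0$.

*Step 5: the energy in a window.* Let $\langle\cdot\rangle$ denote the mean over $|y|\le1$, and set
$$
\mathbf w_n:=\sqrt t\,(\eta,\tfrac12\eta_x,p),\qquad \omega_n:=e^{2i\Theta_0}q/|q| .
$$
Since $\bar qq_x=\frac12\eta_x+ip$ and $|q|\to1$, we have $\langle|\mathbf w_n|^2\rangle=m_t(v_0)+o(1)$. The slow factor $\tilde\omega_n:=e^{-2ikx}\omega_n$ satisfies
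$$
\partial_y\tilde\omega_n=i\sqrt t\,\big(2g_0+p/|q|^2\big)\tilde\omega_n. \tag{3.17}
$$
It is bounded in $H^1(-1,1)$, so we may assume that it converges uniformly. In particular $\omega_n\rightharpoonup0$ and $\omega_n^2\rightharpoonup0$.

Integration by parts shows that the weak limit of $\mathbf w_n\omega_n$ has the form $(\hat\eta,-ik\hat\eta,\hat p)$. Insert this in the definition of $u_n$, and use $1+\zeta k=\zeta\lambda$ and $\zeta^2-1=2k\zeta$. The result is
$$
2k\,u=\lambda\hat\eta-\hat p .
$$
Define
$$
\mathbf w_n^*:=\alpha\operatorname{Re}\big[(1,-ik,-\lambda)\,e^{i\arg u_0+iy^2/(2h)}\,\bar\omega_n\big].
$$
Since $1+k^2=\lambda^2$, we find, using (3.16),
$$
\langle|\mathbf w_n^*|^2\rangle\to\lambda^2\alpha^2,\qquad \langle\mathbf w_n\cdot\mathbf w_n^*\rangle\to2k\lambda\alpha|u_0|\ge\lambda^2\alpha^2 .
$$
Consequently
$$
\langle|\mathbf w_n-\mathbf w_n^*|^2\rangle\le m_t(v_0)-\mathcal H_*(v_0)+o(1).
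$$
This proves the first assertion.

If $m_t(v_0)\to\mathcal H_*(v_0)$, then $\mathbf w_n-\mathbf w_n^*\to0$ in $L^2$, so $\mathbf w_n\rightharpoonup0$. By (3.17), the limit of $\tilde\omega_n$ is then constant. As a function of $v$, the quantity $-4k^3/\lambda=2k(v+2\lambda)$ has first derivative $2k$ and second derivative $-1/h$. So the phase in (1.3) with constant $\Phi$ equals $2k_0x-y^2/(2h)$ plus a constant, up to $o(1)$. Since $v_0$ is a Lebesgue point, $\mathbf w_n^*$ agrees with $\sqrt t\,\mathbf R_{\gamma_n}$ up to $o(1)$ in $L^2(-1,1)$, for suitable $\gamma_n$. Hence $D_t(v_0)\to0$. ∎

### 3.5. The solitons

**Lemma 3.6.** *Let $q\in\mathcal E$, and let $\phi$ be a normalized eigenfunction of $L$ with eigenvalue $\lambda\in(-1,1)$. Then $\|\phi\|_\infty\ge\mu^2/\sqrt{2E}$ and $E\ge\frac83\mu^3$. If $E=\frac83\mu^3$, then $|\phi|$ has a unique maximum point $x_0$, the ratio $\phi_1/\phi_2$ is constant, and*
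$$
q=-(\phi_1/\phi_2)\,Q_\lambda(\cdot-x_0).
$$

*Proof.* Differentiating (3.2) gives
$$
\phi''=\mu^2\phi+\begin{pmatrix}\eta&q'\\ \bar q'&\eta\end{pmatrix}\phi .
$$
The matrix has norm at most $\sqrt{2\mathcal H}$, so
$$
\|\phi'\|_2^2+\mu^2\le\sqrt{2E}\,\|\phi\|_4^2 .
$$
The first claim follows from $\|\phi\|_4^2\le\|\phi\|_\infty$.

Let $f=|\phi|$. The inequality of Sz.-Nagy [Na] states that $\|f\|_4^4\le3^{-1/2}\|f'\|_2\|f\|_2^3$, with equality only for multiples of translated and dilated hyperbolic secants. Hence
$$
2E\ge\sqrt3\,\frac{(\|f'\|_2^2+\mu^2)^2}{\|f'\|_2}\ge\frac{16}3\mu^3 .
$$
Equality forces $f=\sqrt{\mu/2}\operatorname{sech}(\mu(x-x_0))$ and $\|f'\|_2=\|\phi'\|_2$. So $\phi$ is $f$ times a constant vector. The first row of (3.2) then gives $q=(\phi_1/\phi_2)(f'/f+i\lambda)$. ∎

Let $\phi_j(\cdot,t):=\psi_+(\cdot,t,\zeta_j)/\|\psi_+(\cdot,t,\zeta_j)\|_2$. By (3.4) and Lemma 3.4, the denominator does not depend on $t$. At $\zeta_j$ we have $k=i\mu_j$ and $\psi_-=c_j\psi_+$. The bounds on both $\mathbf m_+$ and $\mathbf m_-$ therefore give
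$$
|\phi_j(x,t)|\le C_j\exp\big(-\mu_j|x+2\lambda_jt|+o(\sqrt{|x|+t})\big).
$$
Let $x_j(t)$ be a maximum point of $|\phi_j(\cdot,t)|$. The maximum is bounded below by Lemma 3.6, so
$$
x_j(t)=-2\lambda_jt+o(\sqrt t). \tag{3.18}
$$
Since $J(\phi_j)=0$, we may define a real $\gamma_j(t)$ by $e^{i\gamma_j(t)}:=-(\phi_{j,1}/\phi_{j,2})(x_j(t),t)$.

### 3.6. The solution for large $t$

*Step 1: the energy balance.* Apply Proposition 3.5 and dominated convergence on the $\Lambda$-good velocities, and then let $\Lambda\to\infty$. This gives
$$
\int_{|v|>2}(\mathcal H_*-m_t)_+\,dv\to0. \tag{3.19}
$$

Take any sequence $t_n\to\infty$. Along a subsequence, for every $j$, the functions $e^{-i\gamma_j}q(\cdot+x_j,t_n)$ converge locally uniformly and weakly in $H^1_{\rm loc}$ to some $q^j\in\mathcal E$. The correspondingly translated and rotated eigenfunctions are bounded in $H^1$. They converge to a nonzero eigenfunction for $q^j$ with eigenvalue $\lambda_j$. Its modulus is maximal at $0$, and its components have ratio $-1$ there. By Lemma 3.6, $E(q^j)\ge\frac83\mu_j^3$.

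By (3.18), the points $x_j(t)$ separate from each other and from the region $|x|>2t-\sqrt t$. That region carries energy at least $\int_{|v|>2}m_t\,dv$. Lower semicontinuity, (3.19) and (1.4) now give
$$
E\ge\sum_jE(q^j)+\limsup_n\int_{|v|>2}m_{t_n}\,dv\ge\frac83\sum_j\mu_j^3+E_{\rm rad}=E .
$$
So equality holds throughout, and $q^j=Q_{\lambda_j}$ by Lemma 3.6. The sequence was arbitrary. Hence, as $t\to\infty$,
$$
e^{-i\gamma_j}q(\cdot+x_j,t)\rightharpoonup Q_{\lambda_j}\ \text{ in }H^1_{\rm loc},\qquad m_t\to\mathcal H_*\ \text{ in }L^1(\{|v|>2\}). \tag{3.20}
$$

*Step 2: the radiation.* Every sequence of times has a subsequence along which $m_t\to\mathcal H_*$ almost everywhere. By Proposition 3.5 and the bound on the set of bad velocities, $D_t\to0$ locally in measure on $\{|v|>2\}$. Since $|\mathbf R_\gamma|^2\le2\mathcal H_*(x/t)/t$, the function $D_t$ is bounded by a constant times the sum of $m_t$ and a moving average of $\mathcal H_*$. This majorant converges in $L^1$, so
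$$
\int_{|v|>2}D_t\,dv\to0 .
$$
By averaging over shifts, there is a grid $\{v_i\}$ of spacing $2/\sqrt t$ with
$$
\frac2{\sqrt t}\sum_{|v_i|>2}D_t(v_i)\le\int_{|v|>2}D_t\,dv .
$$
On the window $|x-v_it|<\sqrt t$, let $\Phi$ be a minimizing $\gamma$ if $|v_i|>2$, and $0$ otherwise. With $O_t:=\{|x|>2t+\sqrt t\}$, we obtain
$$
\big\|(\eta,\bar qq_x)-(\eta_{\rm rad},w_{\rm rad})\big\|_{L^2(O_t)}\to0 .
$$

Because $\mathcal H_*\in L^1$, the $L^2$ norm of the radiation tends to zero on the complement of $O_t$. It also tends to zero uniformly on unit intervals. As $\eta$ is bounded in $H^1$, it follows that $\eta\to0$ uniformly on $O_t$. Therefore
$$
q_x-qw_{\rm rad}=q(\bar qq_x-w_{\rm rad})-\eta q_x\to0\quad\text{in }L^2(O_t).
$$
The first $N$ solitons are negligible on $O_t$, so this region contributes nothing to the limit in (1.5).

*Step 3: the interior.* The energy in $O_t$ lies between $\int_{|v|>2+2/\sqrt t}m_t\,dv$ and $\int_{|v|>2}m_t\,dv$. By (3.20) it tends to $E_{\rm rad}$. So the energy in the complement of $O_t$ tends to $\frac83\sum_j\mu_j^3$.

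By (3.20), the inner product of $(\eta,q_x)$ with $(\eta_j,\partial_xq_j)$ tends to $\frac83\mu_j^3$. By (3.18), different solitons are asymptotically orthogonal. Expanding the square over the complement of $O_t$ gives $\frac83\sum_{j>N}\mu_j^3$ in the limit. This proves (1.5) and Theorem 1.1.

If there are exactly $N$ eigenvalues, then $\eta-\sum_j\eta_j$ is bounded in $H^1$, and its $L^2$ norm tends to zero uniformly on unit intervals. It therefore tends to zero in $L^\infty$, as stated after the theorem. ∎

### Remark

The proof determines the modulus of $u_0$ in (3.16), where equality must hold, but not its argument. This is why $\Phi$ is described only as constant on the scale $\sqrt t$. For weighted data the phase is a fixed profile plus a multiple of $\log t$ [Va, WF]. We do not claim such a formula for general finite-energy data. On zero background, Chen [Ch] has shown that the fixed-profile logarithmic ansatz fails for some $L^2$ data. The limit $t\to-\infty$ follows by applying Theorem 1.1 to $\overline{q(x,-t)}$.
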